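\documentclass[11pt, oneside]{amsart}
\usepackage[top=1.5in,bottom=1in,left=1in,right=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[linktocpage=true,colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{theoremp}{Theorem}
\newtheorem*{propositionp}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}

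\title{Steinberg slices and integral Hitchin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $n\geq 3$ the group $\SL_n(\Z)$ contains the image of a Zariski dense Hitchin representation of a closed surface of genus two. This settles the existence of integral Hitchin representations in the remaining dimensions, which are the even $n\geq 6$. When $n\not\equiv 2 \pmod 4$, we find such a genus two group in every subgroup of finite index. When $n\equiv 2\pmod 4$, we find one in every principal congruence subgroup of odd level, and we show that there is none at level four. The proof moves the boundary monodromy of a one-holed torus along a Steinberg cross-section until an integral point of the universal centralizer can be used to double the torus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

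\section*{Introduction}
Let $G=\SL_n$ with $n\geq 3$, and let $S$ be a closed oriented surface of genus at least two. A representation $\pi_1(S)\longrightarrow G(\R)$ is called \emph{Hitchin} \cite{Hit} if it can be deformed to the composition of a Fuchsian representation with the irreducible representation
\[\tau\colon \SL_2(\R)\longrightarrow G(\R).\]
Labourie \cite{Lab} and Fock and Goncharov \cite{FG} proved that these representations are faithful. If a Hitchin representation is Zariski dense and takes values in $G(\Z)$, its image is therefore a \emph{thin} surface group, meaning that it is Zariski dense and has infinite index. We consider the problem of deciding for which $n$ such representations exist, and we show that they exist for all $n\geq 3$.

\subsection*{The odd-dimensional setting}
The first examples are the triangle groups in dimension three found by Kac and Vinberg \cite{KV}. Long, Reid, and Thistlethwaite \cite{LRT} produced infinite families in $\SL_3(\Z)$. Long and Thistlethwaite then treated $n=4$ by an explicit computation \cite{LT4}, and every odd $n$ by bending \cite{LTodd}. Audibert \cite{Aud} extended the bending method to many other lattices in split real groups.

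Bending starts from a cocompact Fuchsian group whose image under $\tau$ is already integral. When $n$ is even there is no such group. Indeed, a $\Q$-form of $\SL_2$ with an absolutely irreducible rational representation of even dimension is split, so its arithmetic subgroups are virtually free. As far as we know, no Hitchin representation with values in $\SL_n(\Z)$ has been found for any even $n\geq 6$.

More is known after enlarging the ring. Zshornack \cite{Zsh} obtained examples over certain rings of algebraic integers, and Audibert and Zshornack \cite{AZ} showed that rational points are dense in the Hitchin component. Integral points of the full character variety become Zariski dense over a finite extension of $\Q$, by \cite{CL} in rank two and by \cite{OAI} in every rank. None of these results gives a $\Z$-point on the Hitchin component.

\subsection*{Summary of results}
Write $\Gamma(N)$ for the principal congruence subgroup of level $N$ in $G(\Z)$. Our main result is Theorem \ref{main}:

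\begin{theoremp}
Let $n\geq 3$ and $N\geq 1$, and assume that $N$ is odd if $n\equiv 2\pmod 4$. For every closed oriented surface $S$ of genus at least two, there are Zariski dense Hitchin representations
\[\pi_1(S)\longrightarrow\Gamma(N)\subset\SL_n(\Z),\]
and their images form infinitely many conjugacy classes of subgroups of $\GL_n(\R)$.
\end{theoremp}

The case $N=1$ solves the problem above. To our knowledge, the statement that the genus can be kept equal to two at every level is new even for $n=3$. It has no counterpart for closed arithmetic hyperbolic $3$-manifolds, where the genus must grow along congruence covers \cite{Bel}. The closest earlier result is that of Long and Reid \cite{LR}, who found sequences of higher rank lattices of growing systole which contain surface groups of a fixed genus.

Some restriction on $N$ is necessary, by Proposition \ref{obstruction}:

\begin{propositionp}
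If $n\equiv 2\pmod 4$ and $S$ has even genus, no Hitchin representation of $\pi_1(S)$ takes values in $\Gamma(4)$.
\end{propositionp}

For $n\equiv 2\pmod 4$ and $N$ even, $\Gamma(N)$ still contains thin Hitchin groups, obtained by passing to covers. We do not determine their smallest genus.

Our method comes from the work of B\u{a}libanu \cite{Bal}, who studies a space with a group-valued moment map $\Phi$ through the preimage $\Phi^{-1}(\Sigma)$ of the Steinberg cross-section $\Sigma\subset G$. This \emph{Steinberg slice} is fibered over $\Sigma$, and the multiplicative universal centralizer $\mathfrak{Z}\longrightarrow\Sigma$ acts on its fibers. We apply this idea, over $\R$ and over $\Z$, to the fused double $G\times G$ of \cite{AMM}. Its points are local systems on a one-holed torus, and its moment map is the boundary monodromy
\[\Phi(a,b)=[a,b]=aba^{-1}b^{-1}.\]
We do not use the compactification of $\mathfrak Z$ constructed in \cite{Bal}.

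The argument has two main steps. First, when $a$ has $1$ as an eigenvalue, the Steinberg slice has a section through $(a,b)$. Along this section the characteristic polynomial of the boundary can be prescribed, subject to a single congruence, without losing integrality. The polynomials with distinct positive roots form a connected set, so the Hitchin property is not lost either. Second, we find a polynomial which satisfies this congruence and over which $\mathfrak{Z}$ has an integral point whose eigenvalues alternate in sign. This point plays the role of the reflection in the boundary geodesic, and we use it to double the torus.

\subsection*{Outline}
Section \ref{sec:hitchin} describes the doubling construction and produces a large supply of pairs to which it applies. Section \ref{sec:slice} constructs the section of the Steinberg slice, and Section \ref{sec:arith} constructs the integral points of the universal centralizer. In Section \ref{sec:start} we choose a pair $(a,b)$ for which the congruence condition is as simple as possible. The results stated above are proved in Section \ref{sec:main}.

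\section{Hitchin representations and total positivity}
\label{sec:hitchin}
This section collects the real geometry that we need. Throughout the paper we write
\[\eps=(-1)^{n-1},\]
so that $\eps^n=1$. We realize $\tau=\Sym^{n-1}$ in the monomial basis and extend it to $\GL_2(\R)$.

\subsection{Doubling}
A representation $\rho\colon\pi_1(S)\longrightarrow G(\R)$ is \emph{Hitchin} if there is a path of representations from $\rho$ to $\tau\circ\rho_0$, where $\rho_0\colon\pi_1(S)\longrightarrow\SL_2(\R)$ is discrete and faithful. This property passes to finite covers of $S$. We will use two known results.

\begin{theorem}
\label{known}
Let $\rho$ be a Hitchin representation.
\begin{enumerate}[label=\emph{(\alph*)}]
\item \emph{\cite{Lab, FG}} The representation $\rho$ is discrete and faithful.
\item \emph{(Guichard, see \cite{Sam})} Either $\rho$ is Zariski dense in $G$, or the identity component of its Zariski closure preserves a nondegenerate bilinear form.
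\end{enumerate}
\end{theorem}

Call a pair $(a,b)\in G(\R)^2$ \emph{admissible} if $\eps[a,b]$ has distinct positive eigenvalues. For example, $(\tau(a_0),\tau(b_0))$ is admissible whenever $a_0,b_0\in\SL_2(\R)$ satisfy $\tr[a_0,b_0]<-2$.

\begin{definition}
Let $\Hh$ be the set of pairs which can be joined to one of these examples by a path of admissible pairs. A \emph{reflection} for an admissible pair $(a,b)$ is a matrix $r\in\GL_n(\R)$ which commutes with $[a,b]$, and whose eigenvalues alternate in sign when the eigenlines are ordered by the eigenvalues of $\eps[a,b]$.
\end{definition}

Since $G(\R)$ is connected, $\Hh$ is stable under conjugation by $G(\R)$. Present the genus two surface group as
\[\langle \alpha,\beta,\alpha',\beta'\mid[\alpha,\beta]=[\alpha',\beta']\rangle.\]
The next lemma is a version of the doubling construction of Labourie and McShane \cite{LM}.

\begin{lemma}
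\label{double}
If $(a,b)\in\Hh$ and $r$ is a reflection for $(a,b)$, then the representation
\[\rho_{a,b,r}\colon(\alpha,\beta,\alpha',\beta')\longmapsto(a,\,b,\,rar^{-1},\,rbr^{-1})\]
is Hitchin.
\end{lemma}
\begin{proof}
Up to an overall sign, which does not affect $\rho_{a,b,r}$, the reflections for a given pair form a connected set. We may therefore take $r$ to be the reflection with eigenvalues $1,-1,1,\ldots$, which depends continuously on the pair. This reduces us to the case $(a,b)=(\tau(a_0),\tau(b_0))$ with $\tr[a_0,b_0]<-2$.

Such a pair $(a_0,b_0)$ is the holonomy of a hyperbolic one-holed torus with geodesic boundary \cite[Section 3]{Gol}. If $r_0\in\GL_2(\R)$ is the hyperbolic reflection in the axis of $[a_0,b_0]$, then $\rho_{a_0,b_0,r_0}$ is the holonomy of the doubled surface. Since $r=\pm\tau(r_0)$, the lemma follows.
\end{proof}

\subsection{Totally positive matrices}
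Let $G_{\geq0}$ and $G_{>0}$ be the sets of matrices in $G(\R)$ all of whose minors are nonnegative and positive, respectively. Define
\[u_+=\tau\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad u_-=\tau\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad w=\tau\begin{pmatrix}0&1\\-1&0\end{pmatrix}.\]
Then $w^2=\eps$ and $u_-wu_-=u_+$. The following facts are standard \cite{Pin, Lus}.
\begin{itemize}
\item The set $G_{>0}$ is open and connected, and it is a two-sided ideal in the monoid $G_{\geq0}$.
\item Every element of $G_{>0}$ has distinct positive eigenvalues.
\item The monoid $G_{\geq0}$ contains the positive diagonal matrices of $G(\R)$ and the \emph{Chevalley generators} $1+tE_{i,i\pm1}$ with $t\geq0$.
\item The map $\tau$ sends elements of $\SL_2(\R)$ with nonnegative entries to $G_{\geq0}$, and those with positive entries to $G_{>0}$.
\item The map $g\longmapsto wg^{-1}w^{-1}$ preserves $G_{>0}$, by Jacobi's formula for the minors of an inverse.
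\end{itemize}

\begin{proposition}
\label{model}
Suppose that $a\in G(\R)$ has distinct positive eigenvalues. There are $q_1,q_2\in G(\R)$ such that $(a,b)\in\Hh$ for every $b\in q_1G_{>0}\,q_2$.
\end{proposition}
\begin{proof}
Let $d\in G(\R)$ be diagonal with distinct positive entries. There is a unique upper unitriangular matrix $u(d)$ which conjugates $d$ to $du_+$. Then $k(d)=u_-u(d)$ depends continuously on $d$, and
\[k(d)\,d\,k(d)^{-1}=u_-du_+u_-^{-1}=u_-du_-w.\]
For $g\in G_{>0}$ set $b(d,g)=k(d)^{-1}w^{-1}g\,k(d^{-1})$. We obtain
\[k(d)\,[d,b(d,g)]\,k(d)^{-1}=\eps\,(u_-du_-)\,g\,(u_-d^{-1}u_-)\,(wg^{-1}w^{-1})\in\eps\,G_{>0},\]
so the pair $(d,b(d,g))$ is admissible.

As $d$ ranges over diagonal matrices with decreasing positive entries and $g$ ranges over $G_{>0}$, these pairs form a connected family. When $d$ and $g$ lie in the image of $\tau$, the pair is the image of the one given by the same formulas for $n=2$, whose commutator has trace less than $-2$. Hence the whole family lies in $\Hh$. Finally, $a$ is conjugate under $G(\R)$ to such a matrix $d$.
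\end{proof}

\begin{lemma}
\label{approx}
Let $q\in G(\R)$, $b_0\in G(\Z)$, and $M\geq1$. Both $qG_{>0}$ and $G_{>0}\,q$ meet $b_0\Gamma(M)$.
\end{lemma}
\begin{proof}
The open set $qG_{>0}$ contains a point $q'\in G(\Q)$. Write $q'^{-1}b_0=\prod_j x_j(t_j)$, where each $x_j(t)$ is a Chevalley generator and $t_j\in\Q$. The matrix $q'\prod_jx_j(t_j+K)$ is a polynomial in $K$ with rational coefficients and constant term $b_0$. If $K$ is a large and sufficiently divisible integer, this matrix lies in both $b_0\Gamma(M)$ and $qG_{>0}$. The other case is symmetric.
\end{proof}

\section{Steinberg slices in the fused double}
\label{sec:slice}
Here we construct a section of the Steinberg slice of $\Phi$ and describe its integral points. Let $V=\Z^n$. For a vector $v$ and a covector $\xi$, we write $v\otimes\xi$ for the endomorphism $x\longmapsto\xi(x)v$. Matrices act on covectors from the right.

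\subsection{The cross-section}
For the Coxeter element $\dot c$ which shifts the standard basis cyclically, the cross-section of Steinberg \cite{Ste} is
\[\Sigma=\{(1+e_1\otimes\eta)\,\dot c\mid\eta(e_1)=0\}.\]
It is obtained by varying the first row of $\dot c$. The next lemma describes what happens when one varies the first row of a more general matrix. It is a form of the pole placement theorem of control theory \cite{Won}.

\begin{lemma}
\label{row}
Let $\Lambda$ be $\Z$ or $\R$, and let $X$ be an endomorphism of $\Lambda^n$. Suppose that
\[v,\;Xv,\;\ldots,\;X^{n-2}v,\;e\]
is a basis. Let $\nu$ and $\lambda$ be the coefficients of $e$ in $X^{n-1}v$ and in $Xe$, and assume that $\nu\neq0$. Then
\[\zeta\longmapsto\det(z-X-v\otimes\zeta)\]
is an affine bijection from the set of covectors to the set of monic polynomials $F\in\Lambda[z]$ of degree $n$ with $F(\lambda)\in\nu\Lambda$.
\end{lemma}
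\begin{proof}
In the given basis, $X+v\otimes\zeta$ is a Hessenberg matrix with subdiagonal $(1,\ldots,1,\nu)$ and an arbitrary first row $(x_1,\ldots,x_n)$. For $1\leq j<n$, let $Q_j$ be the characteristic polynomial of its lower right block of size $n-j$. Then $Q_j$ is monic, does not depend on $\zeta$, and satisfies $Q_j(\lambda)\in\nu\Lambda$. Expansion along the first row gives
\[\det(z-X-v\otimes\zeta)=zQ_1-x_1Q_1-\cdots-x_{n-1}Q_{n-1}-\nu x_n.\]
Since $Q_1,\ldots,Q_{n-1},1$ is a basis for the polynomials of degree less than $n$, the lemma follows.
\end{proof}

In particular, if $v$ is a cyclic vector for $h\in G(\R)$, then the set $\{(1+v\otimes\eta)h\mid\eta(v)=0\}$ contains a matrix with the same characteristic polynomial as $\dot c$. It is therefore a conjugate of $\Sigma(\R)$.

\subsection{A section of the slice}
Fix $N\geq1$ and put $L=N^2$. If $a,b\in\Gamma(N)$, then $[a,b]\in\Gamma(L)$. We define an integral matrix $X(a,b)$ by
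\[\eps[a,b]=\eps+L\,X(a,b).\]
A monic real polynomial of degree $n$ will be called \emph{admissible} if, as $\theta$ runs over its roots, the numbers $\eps+L\theta$ are distinct, positive, and have product $1$. The admissible polynomials form a path-connected set, because they are parametrized by an open Weyl chamber.

\begin{definition}
\label{starting}
A pair $(a,b)\in\Hh\cap\Gamma(N)^2$ is a \emph{starting pair} if there is a vector $v\in V$ such that
\begin{enumerate}[label=(\alph*)]
\item the matrix $Y=(a-1)/N$ kills $v$ and induces an automorphism of $V/\Z v$;
\item the matrix $X=X(a,b)$ and the vector $v$ satisfy the hypotheses of Lemma \ref{row} over $\Z$, for some choice of $e$.
\end{enumerate}
The resulting integers $(\nu,\lambda)$ are called a \emph{defect} of the pair. We choose $e$ so that $\nu>0$.
\end{definition}

Modulo $\nu$, the invertible matrix $\eps+LX$ is block triangular with last diagonal entry $\eps+L\lambda$. Hence $\eps+L\lambda$ is prime to $\nu$.

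\begin{proposition}
\label{section}
Let $(a,b)$ be a starting pair with defect $(\nu,\lambda)$, and let $F\in\Z[z]$ be an admissible polynomial such that $F(\lambda)\equiv0\pmod\nu$. There is a pair $(a',b')\in\Hh\cap\Gamma(N)^2$ for which $X(a',b')$ has characteristic polynomial $F$.
\end{proposition}
\begin{proof}
Write $h=[a,b]$. Given a real covector $\xi$ with $\xi(v)=0$, let $y=1+Nv\otimes\xi$ and define
\[a_\xi=yay^{-1},\qquad b_\xi=by^{-1}.\]
Then $b_\xi a_\xi^{-1}b_\xi^{-1}=ba^{-1}b^{-1}$. Since $av=v$, we also have $a_\xi=a+Lv\otimes\xi Y$. Therefore
\begin{equation}
\label{moved}
[a_\xi,b_\xi]=(1+Lv\otimes\eta)\,h,\qquad\text{where }\eta=\xi Ya^{-1}.
\end{equation}
By Definition \ref{starting}(a), the map $\xi\longmapsto\eta$ is an automorphism of the annihilator of $v$ over $\Z$. So $\xi\longmapsto(a_\xi,b_\xi)$ is a section of $\Phi$ over a conjugate of the Steinberg cross-section.

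Now let $F'$ be any admissible polynomial. Over $\R$, Lemma \ref{row} gives a unique covector $\zeta$ such that $X+v\otimes\zeta$ has characteristic polynomial $F'$. Setting $\eta=\eps\zeta h^{-1}$, we get
\[\eps+L(X+v\otimes\zeta)=\eps(1+Lv\otimes\eta)h.\]
The left side has determinant $1$, so $\eta(v)=0$. By \eqref{moved}, $\eta$ corresponds to a pair $(a_\xi,b_\xi)$, which is admissible and depends continuously on $F'$.

When $F'$ is the characteristic polynomial of $X$, this pair is $(a,b)\in\Hh$. The set of admissible polynomials is path-connected, so all of these pairs lie in $\Hh$. When $F'=F$, Lemma \ref{row} shows that $\zeta$ is integral. Then $\xi$ is integral as well, and $a_\xi,b_\xi\in\Gamma(N)$.
\end{proof}

\section{Integral points of the universal centralizer}
\label{sec:arith}
Suppose that $F,P\in\Z[z]$ generate the unit ideal. If an integral matrix $X$ has characteristic polynomial $F$, then $P(X)$ is an element of $\GL_n(\Z)$ which commutes with $X$. In this way the pair $(F,P)$ gives an integral point of the universal centralizer, and this point acts on every integral matrix with characteristic polynomial $F$. When the roots of $P$ interlace those of $F$, the eigenvalues of $P(X)$ alternate in sign. In this section we construct such pairs with $F$ admissible and with a prescribed root modulo $\nu$.

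\subsection{Jacobi matrices}
Given $t_1,\ldots,t_n$ in a commutative ring, define
\begin{equation}
\label{Prec}
P_{-1}=0,\qquad P_0=1,\qquad P_i=(z-t_i)P_{i-1}-P_{i-2}.
\end{equation}
Consecutive polynomials in this sequence generate the unit ideal. Over $\R$, they have real roots which strictly interlace. Put $d_i=\eps+Lt_i$, and let $J$ be the symmetric tridiagonal matrix with diagonal $d_1,\ldots,d_n$ and off-diagonal entries $L$. Its leading principal minors satisfy
\begin{equation}
\label{Drec}
\Delta_{-1}=0,\qquad\Delta_0=1,\qquad\Delta_i=d_i\Delta_{i-1}-L^2\Delta_{i-2}.
\end{equation}
When $L$ is invertible we have $\Delta_i=(-L)^iP_i(-\eps/L)$. Over $\R$, the eigenvalues of the leading $i\times i$ block of $J$ are the numbers $\eps+L\theta$ with $P_i(\theta)=0$.

\begin{lemma}
\label{localJ}
There is a constant $B\geq 2n^3$, depending only on $n$, with the following property. Let $p>B$ be a prime which does not divide $L$, and let $\mu,m\in\Z_p^\times$. Then there are $d_1,\ldots,d_n\in\Z_p$ such that
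\[\Delta_n=1,\qquad\det(J-\mu)=0,\qquad\Delta_1,\ldots,\Delta_{n-1}\in\Z_p^\times,\qquad\Delta_{n-1}\not\equiv m\pmod p.\]
\end{lemma}
\begin{proof}
We first work over $\F_p$. Let $\Delta_i'$ be the leading principal minors of $J-\mu$. Choose $d_1,\ldots,d_{n-3}$ successively so that $\Delta_i\Delta'_i\neq0$ for $i\leq n-3$. Then $\Delta_{n-2}$ and $\Delta'_{n-2}$ are nonconstant affine functions of $d_{n-2}$, with zeros
\[L^2\Delta_{n-4}/\Delta_{n-3}\qquad\text{and}\qquad\mu+L^2\Delta'_{n-4}/\Delta'_{n-3}.\]
These zeros are distinct if $n=3$. If $n\geq4$, they are distinct for all but at most two values of $d_{n-3}$, which we avoid.

Consider the equations $\Delta_n=1$ and $\Delta'_n=0$ in the variables $(d_{n-2},d_{n-1},d_n)$. They have an $\F_p$-solution with $\Delta'_{n-2}=0$ and $d_n=\mu$, because the first equation is then linear in $d_{n-1}$ with coefficient $\mu\Delta_{n-2}\neq0$. At this solution, the Jacobian determinant with respect to $(d_{n-1},d_n)$ is
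\[-L^2\mu\,\Delta_{n-2}\Delta'_{n-3}\neq0.\]
The solution is therefore a smooth rational point, and the component through it is a geometrically irreducible curve $C$ over $\F_p$. It has degree at most $9$, and the functions $d_{n-2}$ and $\Delta_{n-2}$ are nonconstant on it.

We claim that $\Delta_{n-1}$ is also nonconstant on $C$. If it were equal to a constant $\gamma$, we would have
\[\gamma d_n=1+L^2\Delta_{n-2}\qquad\text{and}\qquad d_{n-1}\Delta_{n-2}=\gamma+L^2\Delta_{n-3}.\]
Then $\gamma\neq0$, and all the coordinates are rational functions of $d_{n-2}$. At $d_{n-2}=\infty$, the function $d_{n-1}$ vanishes, so $d_n$ and $\Delta'_{n-1}$ both have simple poles. It follows that $\Delta'_n=(d_n-\mu)\Delta'_{n-1}-L^2\Delta'_{n-2}$ has a double pole, which is a contradiction.

By B\'ezout's theorem, the product of the Jacobian with $\Delta_{n-2}\Delta_{n-1}(\Delta_{n-1}-m)$ has a bounded number of zeros on $C$. By the Weil bound, $C$ has an $\F_p$-point outside these zeros once $p$ is large. Hensel's lemma lifts this point to $\Z_p$.
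\end{proof}

We also need a weak form of Artin's conjecture on primitive roots. The argument is that of Gupta and Murty \cite{GM}.

\begin{lemma}
\label{artin}
Let $u_1,\ldots,u_{17}\in\Q^\times$ be multiplicatively independent. Suppose that $4\mid Q$, and that $c$ and $(c-1)/2$ are integers prime to $Q$. There are infinitely many primes $p\equiv c\pmod Q$ modulo which some $u_j$ has order divisible by $(p-1)/2$.
\end{lemma}
\begin{proof}
By the lower bound sieve \cite[Lemma 1]{HB}, there are $\gg x/\log^2x$ primes $p\leq x$ with $p\equiv c\pmod Q$ such that $(p-1)/2$ has no prime factor below $x^{1/5}$.

Suppose that five given $u_j$ generate a subgroup of $\F_p^\times$ of order at most $y$. By the pigeonhole principle, $p$ divides the numerator of a nonzero number $\prod u_j^{e_j}-1$ with $|e_j|\leq y^{1/5}$. There are $O(y)$ such numbers, and each has $O(y^{1/5})$ prime factors. Taking $y=x^{4/5}$, we discard $O(x^{24/25})$ primes $p$ in this way.

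For each remaining $p$, the number $(p-1)/2$ has at most four prime factors $q$. For each of them, at most four of the $u_j$ are $q$-th powers modulo $p$. Hence some $u_j$ is not a $q$-th power for any such $q$.
\end{proof}

\subsection{Units with alternating signs}
Call the level $N$ \emph{normalized} if it is divisible by every odd prime up to $B$, and if it is odd when $n\equiv2\pmod4$ and even otherwise.

\begin{proposition}
\label{units}
Suppose that $N$ is normalized, that $\nu\geq1$ is prime to $2L(L-1)$, and that $\eps+L\lambda$ is prime to $\nu$. There are monic polynomials $F,P\in\Z[z]$ of degrees $n$ and $n-1$ such that
\begin{enumerate}[label=\emph{(\alph*)}]
\item $F(\lambda)\equiv0\pmod\nu$;
\item $F$ and $P$ generate the unit ideal of $\Z[z]$;
\item the roots of $F$ and $P$ are real and strictly interlace;
\item $F$ is admissible, and $\eps+L\theta>1$ for $n-1$ of its roots $\theta$.
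\end{enumerate}
\end{proposition}

It is easy to satisfy (a), (b), and (c) with $F=P_n$. The difficulty is the equation $\Delta_n=1$ contained in (d). We solve it by replacing $P_{n-2}$ with one of its odd powers in the last step of \eqref{Prec}. Powers of units are used in a similar way to shorten division chains in \cite{CW}.

\begin{proof}
\emph{Step 1: Residues.} Put $m=1$ if $n$ is even and $m=L-1$ if $n$ is odd. Every prime factor of $\nu$ exceeds $B$, so we may apply Lemma \ref{localJ} to each of them with $\mu=\eps+L\lambda$. We obtain $\bar t_1,\ldots,\bar t_n\in\Z/\nu$ such that the associated minors $\bar\Delta_i$ and the difference $\bar\Delta_{n-1}-m$ are units, and
\[\bar\Delta_n=1,\qquad\bar P_n(\lambda)=0.\]
Let $e$ be a positive even integer such that $\bar P_{n-2}^{\,e}=1$ in the finite ring $(\Z/\nu)[z]/(\bar P_{n-1})$.

Define signs $\delta_0,\ldots,\delta_{n-1}$ as follows. If $N$ is even, let $\delta_i=\eps^i$. If $N$ is odd, so that $n\geq6$, let $\delta_1=\delta_{n-1}=-1$ and let the other $\delta_i$ be $1$. The number of indices $i$ with $(\delta_{i-1},\delta_i)=(1,-1)$ is $0$ if $n$ is odd, $n/2$ if $4\mid n$, and $2$ otherwise. In every case it is even.

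\emph{Step 2: Minors.} We will choose positive integers $\Delta_1,\ldots,\Delta_{n-1}$ which satisfy
\begin{equation}
\label{congs}
\begin{aligned}
\Delta_i&\equiv\eps^i\pmod L,&\qquad\Delta_i&\equiv\delta_i\pmod4,\\
\Delta_i&\equiv\bar\Delta_i\pmod\nu,&\qquad\Delta_i&\equiv-L^2\Delta_{i-2}\pmod{\Delta_{i-1}},
\end{aligned}
\end{equation}
and $\Delta_i>(2L+1)\Delta_{i-1}$. For $i\leq n-2$, use Dirichlet's theorem to choose $\Delta_i$ to be a prime larger than $2L\nu me$ which also satisfies $\Delta_i\equiv-1\pmod m$. At the step $i=n-2$, choose seventeen such primes $\ell_1,\ldots,\ell_{17}$, all larger than $m+L^2\Delta_{n-3}$.

We take $\Delta_{n-1}=mp$, where $p$ is a large prime subject to
\[p\equiv-1\pmod{4L},\qquad mp\equiv\bar\Delta_{n-1}\pmod\nu,\qquad mp\equiv-L^2\Delta_{n-3}\pmod{\ell_1\cdots\ell_{17}}.\]
We also require that $p\equiv-1$ modulo each prime which divides $e$ but not $2L\nu$. This residue class is different from $0$ and $1$ modulo every odd prime involved, so Lemma \ref{artin} applies to it and to the numbers $\ell_jL^{2-n}$. We obtain $p$ and a choice of $\Delta_{n-2}=\ell_j$ such that the order of
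\[u=\Delta_{n-2}L^{2-n}\]
modulo $p$ is divisible by $(p-1)/2$. The congruences \eqref{congs} now hold for all $i\leq n-1$, and $(p-1)/2$ is prime to $e$.

By \eqref{congs}, each $d_i=(\Delta_i+L^2\Delta_{i-2})/\Delta_{i-1}$ is an integer congruent to $\eps$ modulo $L$. So the $\Delta_i$ arise from integers $t_1,\ldots,t_{n-1}$ with $t_i\equiv\bar t_i\pmod\nu$. Set $P=P_{n-1}$. Since $d_i>2L+1$, the leading block of $J$ of size $n-1$ has all its eigenvalues greater than $1$. Thus $\eps+L\theta>1$ for every root $\theta$ of $P$.

\emph{Step 3: Reciprocity.} Consider the Jacobi symbols
\[\chi_i=\left(\frac{-\Delta_{i-1}}{\Delta_i}\right),\qquad\chi_0=1.\]
By quadratic reciprocity and \eqref{congs}, we have $\chi_i=-\chi_{i-1}$ if $(\delta_{i-1},\delta_i)=(1,-1)$, and $\chi_i=\chi_{i-1}$ otherwise. Step 1 then gives $\chi_{n-1}=1$. Since $-\Delta_{n-2}\equiv1\pmod m$, this means that $-\Delta_{n-2}$ is a square modulo $p$.

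Now $p\equiv3\pmod4$ and $L$ is a square, so both $u$ and $-L^{-n}$ are nonsquares modulo $p$. In particular, $u$ is a primitive root, and $-L^{-n}$ is an odd power of $u$. Because $(p-1)/2$ is prime to $e$, we can choose a positive integer $\kappa\equiv1\pmod e$ such that
\begin{equation}
\label{kappa}
L^nu^\kappa\equiv-1\pmod{\Delta_{n-1}}.
\end{equation}
This congruence holds modulo the factor $m$ because $L\equiv1$ and $u\equiv-1\pmod m$, and $\kappa$ is odd.

\emph{Step 4: The polynomial $F$.} Let $E\in\Z[z]$ be the remainder of $P_{n-2}^\kappa$ on division by $P$, and let $\hat E=(-L)^{n-2}E(-\eps/L)\in\Z$. Evaluate at $-\eps/L$ in the ring $\Z/\Delta_{n-1}$, where $P$ vanishes. Since $\kappa$ is odd, \eqref{kappa} gives
\[L^2\hat E\equiv L^nu^\kappa\equiv-1\pmod{\Delta_{n-1}}.\]
Hence $(1+L^2\hat E)/\Delta_{n-1}$ is an integer. It is congruent to $\eps^{n-1}=\eps$ modulo $L$, so we may write it as $\eps+Lt$ with $t\in\Z$. Define
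\[F=(z-t)P-E.\]
Then
\begin{equation}
\label{detone}
\prod_{F(\theta)=0}(\eps+L\theta)=(-L)^nF(-\eps/L)=(\eps+Lt)\Delta_{n-1}-L^2\hat E=1.
\end{equation}

Since $\kappa\equiv1\pmod e$, we have $E\equiv P_{n-2}\pmod\nu$. It follows that $t\equiv\bar t_n$ and $F\equiv\bar P_n\pmod\nu$, which proves (a). Part (b) holds because $P_{n-2}$ is a unit modulo $P$.

At the $i$-th largest root of $P$, the polynomial $F$ takes the same value as $-P_{n-2}^\kappa$, and this value has sign $(-1)^i$. This proves (c). By interlacing and Step 2, the $n-1$ largest roots of $F$ satisfy $\eps+L\theta>1$. The remaining root satisfies $\eps+L\theta>0$ by \eqref{detone}, which proves (d).
\end{proof}

\section{Construction of a starting pair}
\label{sec:start}
In this section $N$ is normalized. We construct a starting pair whose defect satisfies the hypotheses of Proposition \ref{units}. The matrix $a$ is explicit, and $b$ is found by a sieve inside a translate of $G_{\geq0}$.

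\subsection{The matrix $a$}
\begin{lemma}
\label{polyR}
There is a monic polynomial $R\in\Z[z]$ of degree $n-1$ with $R(0)=\pm1$ such that, as $\theta$ runs over its roots, the numbers $1+N\theta$ are distinct, positive, and have product $1$. If $N$ is odd, we may also require that $R\equiv(z+1)^{n-1}+z^2\pmod2$.
\end{lemma}
\begin{proof}
For $n=3$, the level $N$ is even and we take $R=z^2-Nz-1$. For $n\geq4$, take
\[R=z^{n-1}+Nz+1+z(Nz+1)\Big(H(z)-2T\prod_{i=1}^{n-4}(z-i)\Big),\]
where $H\in\Z[z]$ has degree at most $n-4$ and $T$ is a large positive integer. Then $R(0)=1$, and $\prod(1+N\theta)=(-N)^{n-1}R(-1/N)=1$.

As $T\to\infty$, one root tends to $+\infty$ and the others tend to $-1/N,0,1,\ldots,n-4$. So for large $T$ the roots are real and distinct. All but one of the numbers $1+N\theta$ are positive, and the last is positive because their product is. If $N$ is odd, the polynomials $z^{n-1}+Nz+1$ and $(z+1)^{n-1}+z^2$ agree modulo $2$ at $z=0$ and $z=1$, so a suitable $H$ gives the congruence.
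\end{proof}

Let $e_0,\ldots,e_{n-1}$ be the standard basis of $V$, and put $v=e_0$. Define $Y$ by requiring that $Yv=0$ and that $Y$ acts on the span of $e_1,\ldots,e_{n-1}$ as the companion matrix of $R$. Set
\[a=1+NY\in\Gamma(N).\]
This matrix has distinct positive eigenvalues and satisfies Definition \ref{starting}(a). Since $R(0)=\pm1$, the matrix $Y$ is regular over every field.

\begin{lemma}
\label{localb}
For every prime $p$, there is some $b\in G(\Z_p)$ with $b\equiv1\pmod N$ such that $v$ is a cyclic vector for $X(a,b)$ modulo $p$.
\end{lemma}
\begin{proof}
We first find $Z\in\mathfrak{sl}_n(\F_p)$ such that $v$ is cyclic for $YZ-ZY$. Let $X_0$ be the shift which sends $e_i$ to $e_{i+1}$ and kills $e_{n-1}$. Then $v$ is cyclic for every matrix
\[X_1=X_0+e_1\otimes\xi+c\,e_0\otimes e_0^*,\qquad\xi(e_0)=0.\]
The vectors $Ye_1,\ldots,Y^{n-1}e_1$ form a basis for the span of $e_1,\ldots,e_{n-1}$. We can therefore choose $\xi$, and then $c$, so that $\tr(X_1Y^i)=0$ for $0\leq i<n$. Since $Y$ is regular, this means that $X_1=YZ-ZY$ for some $Z$. Adding a multiple of $e_0\otimes e_0^*$ makes $Z$ traceless.

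There are now three cases. In the first two we use the identity $[a,b]=1+(ab-ba)a^{-1}b^{-1}$.

(i) Suppose that $p\mid N$. Choose $b\in G(\Z_p)$ with $b\equiv1+NZ\pmod{pN}$. Then $X(a,b)\equiv\eps X_1\pmod p$.

(ii) Suppose that $p\nmid N$ and $p>B$. It is enough to find $b\in\GL_n(\F_p)$ such that $v$ is cyclic for $[a,b]$, because the determinant of $b$ can be corrected by the centralizer of $a$. For $b=1+tZa$ we have
\[[a,b]=1+tNX_1b^{-1}.\]
The condition that $v$ is cyclic for $X_1\operatorname{adj}(b)$ is the nonvanishing of a polynomial in $t$ of degree less than $n^3$, and it holds at $t=0$. Since $p>2n^3$, it also holds at some $t\neq0$ for which $b$ is invertible.

(iii) The only remaining case is that $p=2$, $N$ is odd, and $n\geq6$ is even. Modulo $2$, the annihilator of $v$ has a basis $\xi_1,\ldots,\xi_{n-1}$ in which
\[\xi_ia=\xi_{i+1}\quad(i<n-1),\qquad\xi_{n-1}a=\xi_1+\xi_3.\]
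Complete it to a basis with a covector $\xi_0$. Let $a'$ be the companion matrix which has the same characteristic polynomial as $a$ and satisfies $\xi_ia'=\xi_{i-1}$ for $i\geq1$. Both matrices are regular, so $a'=bab^{-1}$ for some $b\in G(\F_2)$, and then $[a,b]=aa'^{-1}$.

If $v$ were not cyclic for this matrix, there would be a nonzero covector $\xi=\sum_{i\geq1}c_i\xi_i$ over $\overline{\F}_2$ and a scalar $\theta\neq0$ with $\xi a=\theta\xi a'$. Comparing the coefficients of $\xi_0,\xi_2,\ldots,\xi_{n-2}$ gives $c_1=c_3=\cdots=c_{n-1}=0$. Comparing those of $\xi_1,\xi_3,\ldots,\xi_{n-3}$ then gives $c_2=\cdots=c_{n-2}=0$, which is a contradiction.
\end{proof}

\subsection{The matrix $b$}
Let $\mathcal{Z}\subset G$ be the closed subscheme, defined over $\Z$, which consists of those $b$ for which
\[v\wedge hv\wedge\cdots\wedge h^{n-2}v=0,\qquad\text{where }h=[a,b].\]

\begin{lemma}
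\label{codim}
The variety $\mathcal{Z}(\C)$ has codimension at least two in $G(\C)$.
\end{lemma}
\begin{proof}
If $b\in\mathcal{Z}(\C)$, then the annihilator $v^\perp$ contains an $h$-stable plane $E$. The equation $Eh=E$ says that $b$ carries the pair of planes $(E,Ea)$ to the pair $(E',E'a)$, where $E'=Eb$. Let
\[j=\dim(E\cap Ea)=\dim(E'\cap E'a).\]
Recall that $a$ has distinct eigenvalues and preserves $v^\perp$. A plane with $j=1$ either has the form $\langle\xi,\xi a\rangle$ or contains an eigenvector, and there are finitely many planes with $j=2$. This bounds the dimensions of the families in which $E$ and $E'$ can vary, as shown in the table below. Pairs of planes which meet in dimension $j$ form a single $G(\C)$-orbit, whose dimension is given in the last column.
\[\begin{array}{c|c|c|c}
j&E\subset v^\perp&E'&\text{orbit}\\ \hline
0&2n-6&2n-4&4n-8\\
1&n-2&n-1&3n-5\\
2&0&0&2n-4
\end{array}\]
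For fixed $E$ and $E'$, the codimension of the set of possible $b$ is the dimension of this orbit. In each row it exceeds the sum of the other two dimensions by at least two.
\end{proof}

\begin{proposition}
\label{sieve}
There is a starting pair $(a,b)$ whose defect $\nu$ is prime to $2L(L-1)$.
\end{proposition}
\begin{proof}
Let $M=2L(L-1)$. By Lemma \ref{localb} and the surjectivity of $G(\Z)\longrightarrow G(\Z/M)$, there is some $b_0\in\Gamma(N)$ with the following property: for every $b\in b_0\Gamma(M)$ and every prime $p\mid M$, the vector $v$ is cyclic for $X(a,b)$ modulo $p$.

Take $q_1$ and $q_2$ as in Proposition \ref{model}. By Lemma \ref{approx}, we can choose
\[b_1\in q_1G_{>0}\cap b_0\Gamma(M)\qquad\text{and}\qquad b_2\in G_{>0}\,q_2\cap\Gamma(M).\]
Let $\mathcal{M}$ be the monoid generated by the Chevalley generators $x(t)$ with $t\in M\Z_{\geq0}$. It is Zariski dense in $G$. For every $g\in\mathcal{M}$, the matrix $b_1gb_2$ lies in $b_0\Gamma(M)$, and $(a,b_1gb_2)\in\Hh$.

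Write $\mathcal{Z}'=b_1^{-1}\mathcal{Z}b_2^{-1}$. Call a prime $p\nmid M$ \emph{bad} for $g\in\mathcal{M}$ if the reduction of $g$ lies in $\mathcal{Z}'(\F_p)$. We will find $g$ with no bad primes. By Lemma \ref{codim}, there is a nonempty Zariski open set $\Omega\subset G(\C)$ such that, for each $g\in\Omega$ and each Chevalley generator $x$, the line $x(\C)g$ does not meet $\mathcal{Z}'(\C)$. An element $g\in\mathcal{M}\cap\Omega$ has finitely many bad primes. Suppose that $p$ is one of them.

Fix a generator $x$ and a residue $t_0\in\F_p$. The equations of $\mathcal{Z}'$, restricted to the line $x(t)g$, generate the unit ideal of $\Q[t]$. So there is a finite set of primes which contains the bad primes of $x(t)g$ for all $t\in M\Z_{\geq0}$. Choose $t\equiv t_0\pmod p$ which is divisible by $M$ and by every prime of this set other than $p$, and which is so large that $x(t)g\in\Omega$. Then every bad prime of $x(t)g$ other than $p$ is already bad for $g$.

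The Chevalley generators generate $G(\F_p)$. By repeating this step we can therefore move the reduction of $g$ to any point of $G(\F_p)$, without creating new bad primes. By Lemma \ref{localb}, some such point lies outside $\mathcal{Z}'$. This lowers the number of bad primes, and by induction we reach an element $g$ which has none.

Put $b=b_1gb_2$ and $X=X(a,b)$. The vectors $v,Xv,\ldots,X^{n-2}v$ are linearly independent modulo every prime, so they are part of a basis of $V$. For $p\mid M$, the vector $v$ is cyclic modulo $p$. Hence $\nu$ is prime to $M$, and in particular it is nonzero.
\end{proof}

\section{Surface groups in congruence subgroups}
\label{sec:main}
We now combine the previous three sections, and then we explain the exception in the case $n\equiv2\pmod4$.

\subsection{Existence}
\begin{theorem}
\label{main}
Let $n\geq3$ and $N\geq1$, and assume that $N$ is odd if $n\equiv2\pmod4$. For every closed oriented surface $S$ of genus at least two, there are Zariski dense Hitchin representations $\pi_1(S)\longrightarrow\Gamma(N)$, and their images form infinitely many conjugacy classes of subgroups of $\GL_n(\R)$.
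\end{theorem}
\begin{proof}
After replacing $N$ by a multiple, we may assume that it is normalized. Proposition \ref{sieve} gives a starting pair whose defect $(\nu,\lambda)$ satisfies the hypotheses of Proposition \ref{units}. Let $F$ and $P$ be the polynomials produced there. By Proposition \ref{section}, there is a pair $(a',b')\in\Hh\cap\Gamma(N)^2$ such that $X'=X(a',b')$ has characteristic polynomial $F$.

Set $r=P(X')$. By Proposition \ref{units}(b) it lies in $\GL_n(\Z)$, and by Proposition \ref{units}(c) it is a reflection for $(a',b')$. Lemma \ref{double} shows that $\rho=\rho_{a',b',r}$ is a Hitchin representation of the genus two surface group. It takes values in $\Gamma(N)$, because this subgroup is normal in $\GL_n(\Z)$.

By Proposition \ref{units}(d), the element $[a',b']$ has $n-1$ eigenvalues of modulus greater than $1$. Since $n\geq3$, no nontrivial power of it preserves a nondegenerate bilinear form. Theorem \ref{known}(b) then implies that $\rho$ is Zariski dense.

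Every closed oriented surface of genus at least two is a finite cover of the surface of genus two. The restriction of $\rho$ to such a cover is again Hitchin and Zariski dense.

Finally, a Zariski dense subgroup contains an element whose trace differs from $n$. It is therefore conjugate to a subgroup of $\Gamma(N')$ for only finitely many $N'$. Applying the construction to the levels $3^kN$ produces infinitely many conjugacy classes.
\end{proof}

By Theorem \ref{known}(a), the images of these representations are surface groups. They have infinite index in $G(\Z)$, since they do not contain $\Z^2$. For $n\geq3$, every subgroup of finite index in $G(\Z)$ contains some $\Gamma(N)$ \cite{BMS}. So if $n\not\equiv2\pmod4$, every subgroup of finite index contains a thin surface group of genus two.

\begin{remark}
The construction cannot begin when $n=2$, because a hyperbolic element of $\SL_2(\Z)$ does not have $1$ as an eigenvalue. This agrees with the fact that $\SL_2(\Z)$ is virtually free.
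\end{remark}

\subsection{An obstruction at level four}
The parity count in Step 1 of the proof of Proposition \ref{units} fails when $N$ is even and $n\equiv2\pmod4$. At levels divisible by four, this failure has a topological cause.

\begin{proposition}
\label{obstruction}
If $n\equiv2\pmod4$ and $S$ has even genus $g$, then no Hitchin representation of $\pi_1(S)$ takes values in $\Gamma(4)$.
\end{proposition}
\begin{proof}
The flat bundle of a Hitchin representation is topologically isomorphic to $\Sym^{n-1}\mathcal{E}$, where $\mathcal{E}$ is an oriented plane bundle with Euler number $\pm(g-1)$. Viewing $\mathcal{E}$ as a complex line bundle, we have
\[\Sym_\R^{n-1}\mathcal{E}\cong\mathcal{E}\oplus\mathcal{E}^{\otimes3}\oplus\cdots\oplus\mathcal{E}^{\otimes(n-1)}.\]
Its second Stiefel--Whitney number is $(n/2)^2(g-1)$ modulo $2$, which is nonzero.

On the other hand, the homology group $H_2(\SL(\Z),\Z)=K_2(\Z)$ of the stable special linear group has order two and is generated by the symbol $\{-1,-1\}$ \cite[Sections 5 and 10]{Mil}. This symbol remains nontrivial in $K_2(\Z/4)$ \cite{DS}. A representation with values in $\Gamma(4)$ therefore sends the fundamental class of $S$ to zero in $H_2(\SL(\Z),\Z)$. Its Stiefel--Whitney number must then vanish.
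\end{proof}

\end{document}
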